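\documentclass[11pt]{article}

\title{Laver Tables and the Buchholz Hydra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\qed}{\hfill {\bf QED}}
\newcommand{\sfH}{{\sf H}}
\newcommand{\bfD}{{\bf D}}
\newcommand{\bfE}{{\bf E}}
\newcommand{\LP}{{\bf LP}}
\newcommand{\PA}{{\bf PA}}
\newcommand{\CABI}{\Pi^1_1\mbox{-}{\bf CA}+{\bf BI}}
\newcommand{\CAo}{\Pi^1_1\mbox{-}{\bf CA}_0}
\newcommand{\crit}{\mathop{\rm crit}}

\begin{document}
\maketitle

\noindent
{\small
{\bf Abstract.}
The statement that the periods of the Laver tables are unbounded is shown to imply, in Peano arithmetic, that the battles of Buchholz's hydra game end. It is therefore unprovable in $\CABI$, and the associated count of critical points outgrows every provably total function of that theory.
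}

\bigskip

This paper applies the double trees of Carlson [\ref{rca}] to an old question about Laver tables: how strong must a theory be to prove that their periods tend to infinity?

For every natural number $n$, exactly one binary operation $*$ on the residues modulo $2^n$ satisfies
$$p*1=p+1 \qquad\mbox{and}\qquad p*(q*r)=(p*q)*(p*r)$$
The resulting structure $A_n$ is the $n$th {\bf Laver table}. Each row $q\mapsto p*q$ is periodic, and we write $\pi_n(p)$ for its period. The sequence $\pi_0(1),\pi_1(1),\ldots$ is nondecreasing and begins $1,1,2,4,4,8,8,8,8,16$. Let $\LP$ be the statement that this sequence is unbounded.

Laver [\ref{rla}] derived $\LP$ from the existence of a nontrivial elementary embedding of a rank $V_\lambda$ into itself. Although $\LP$ is a $\Pi^0_2$ sentence about finite multiplication tables, we know of no proof that avoids large cardinals.

Assuming $\LP$, let $J(k)$ be the largest $n$ with $\pi_n(1)\leq 2^k$, and define
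$$F(0)=0, \qquad F(m+1)=J(F(m))$$
When Laver's embedding exists, $F(m)$ counts the critical points of the algebra it generates that lie below the $m$th term of its critical sequence. Dougherty [\ref{rdo}] showed that $F$ outgrows every primitive recursive function, and Dougherty and Jech [\ref{rdj}] showed that primitive recursive arithmetic does not prove $\LP$. The best lower bounds known to us are due to Qi [\ref{rqi}] and reach the level of $\varepsilon_0$. These results leave open whether $\LP$ is provable in ${\bf ATR}_0$ or $\CAo$, the two strongest of the standard systems of reverse mathematics [\ref{rsi}]. We show that it is not, even after adding full bar induction.

\bigskip

\noindent{\bf Independence Theorem.} $\LP$ is not provable in $\CABI$.

\bigskip

\noindent{\bf Growth Theorem.} Assume $\LP$. Then $F$ eventually dominates every function that is provably total in $\CABI$.

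\bigskip

We do not decide whether $\LP$ is provable in full second order arithmetic or in ${\bf ZFC}$.

Both theorems come from a bound, in terms of $F$, on the length of Buchholz's hydra battles [\ref{rbu}]. The main idea is taken from [\ref{rca}]. There the numerical labels in Buchholz's notations are eliminated by inserting chains of new nodes and recording the chains in a second tree order, and the resulting double trees are compared by coverings. We treat hydras in the same way. The gain is that the steps of a battle become copying operations that never mention labels, and these can be carried out by the embeddings attached to the Laver tables. Two further devices are needed. One lengthens a chain on demand, which handles the label $\omega$. The other stores the number of the current step inside the tree.

The algebra of embeddings in Section \ref{sper} is that of Dougherty and Jech [\ref{rdj}]. Producing new critical points by applying one embedding to a configuration of others is Dougherty's method [\ref{rdo}], which Qi [\ref{rqi}] developed into a calculus of finite patterns. Our copying operations are of the same kind as Qi's. They also resemble the expansion rule for Bashicu matrices [\ref{rhu}]. Informal comparisons between these two systems circulate among students of large numbers, but we know of no proof of a bound beyond the level of $\varepsilon_0$.

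The first three sections are finite combinatorics. The proofs of the two theorems rely on the literature only for Theorem \ref{tbu} and for three elementary facts about Laver tables listed in Section \ref{sper}.

\section{Buchholz Hydras}
\label{shy}

We recall the game of [\ref{rbu}].

All trees are finite and rooted, and the children of each node are ordered from left to right. {\it Ancestor} and {\it descendant} are meant in the proper sense. The {\it subtree at} $x$ consists of $x$ and its descendants. The {\bf listing} of a tree is its preorder: the root comes first, followed by the listings of the subtrees at its children from left to right. So the {\bf last node} of a tree is its rightmost leaf.

\begin{dfn}
A {\bf hydra} is a tree in which every node other than the root has a label $v\leq\omega$, and the children of the root have label $0$. It is {\bf dead} if it consists of the root alone.
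\end{dfn}

\begin{dfn}
Assume $\sfH$ is a hydra that is not dead, $\sigma$ is its last node and $n<\omega$. The hydra $\sfH(n)$ is defined by cases.
\begin{itemize}
\item[{\rm (H1)}]
$\sigma$ has label $0$. Delete $\sigma$. If its parent $\tau$ is not the root, add $n$ copies of what remains of the subtree at $\tau$, attached as new last children of the parent of $\tau$.
\item[{\rm (H2)}]
$\sigma$ has label $u+1$. Let $\varepsilon$ be the nearest ancestor of $\sigma$ with label at most $u$. Replace $\sigma$ by a copy of the subtree at $\varepsilon$, giving label $u$ to the copy of $\varepsilon$ and label $0$ to the copy of $\sigma$.
\item[{\rm (H3)}]
$\sigma$ has label $\omega$. Change this label to $n+1$.
\end{itemize}
The {\bf battle} with $\sfH$ is the sequence given by $\sfH_0=\sfH$ and $\sfH_{t+1}=\sfH_t(t+1)$. It {\bf ends} if some $\sfH_t$ is dead, and that $t$ is its {\bf length} $\ell(\sfH)$.
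\end{dfn}

Let $\sfH^n$ be the hydra with a single branch: the root, one node labeled $0$, and then $n$ nodes labeled $\omega$.

\begin{thm}[Buchholz]
\label{tbu}
Every battle ends. Moreover:
\begin{enumerate}
\item
$\CABI$ does not prove that the battle with $\sfH^n$ ends for all $n$.
\item
The function $n\mapsto\ell(\sfH^n)$ eventually dominates every function that is provably total in $\CABI$.
\end{enumerate}
\end{thm}

See Theorems I, III and IV of [\ref{rbu}]. The last of these is stated for ${\bf ID}_\omega$, which has the same arithmetical theorems as $\CABI$.

\section{Double Trees and Copying}
\label{sdo}

Our double trees differ from those of [\ref{rca}] in three ways. They are ordered from left to right, some nodes carry a mark, and the second order is only required to be contained in the first.

\begin{dfn}
A {\bf double tree} is a tree in which every node $x$ other than the root is assigned an ancestor $tg(x)$, its {\bf target}, and is declared to be {\bf marked} or unmarked. Write $x<_1y$ if $x$ is an ancestor of $y$, and $x<_2y$ if $x$ is obtained from $y$ by taking targets one or more times. An {\bf inert leaf} is an unmarked leaf whose target is the root.
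\end{dfn}

\begin{dfn}
Assume $\bfD$ and $\bfE$ are double trees. A {\bf covering} of $\bfE$ into $\bfD$ is an injection $\varphi$ of the nodes of $\bfE$ into the nodes of $\bfD$ such that
\begin{enumerate}
\item
$\varphi$ preserves the order of the listing,
\item
$x<_iy$ implies $\varphi(x)<_i\varphi(y)$ for $i=1,2$, and
\item
if $x$ is marked then $\varphi(x)$ is marked and $tg(\varphi(x))=\varphi(tg(x))$.
\end{enumerate}
If there is such a covering, we say that $\bfD$ can be {\bf trimmed} to $\bfE$.
\end{dfn}

We will use three kinds of trimming.
\begin{itemize}
\item
Delete some nodes, none of which is the root or the target of a remaining node. Each remaining node takes its nearest remaining ancestor as parent.
\item
Unmark a node $x$ and replace its target by any $z<_2x$.
\item
If the last $i$ nodes are inert leaves with a common ancestor $y$, make them the last children of $y$.
\end{itemize}

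\begin{dfn}
\label{dmove}
Assume $\bfD$ is a double tree whose last node $s$ is not the root, and $w\leq 2$. Let $e$ be the parent of $s$ if $w=0$, and let $e=tg(s)$ otherwise. Assume $e$ is not the root, and assume $s$ is marked if $w=2$. Let $S$ be the set of nodes other than $s$ in the subtree at $e$.

The {\bf move of width $w$} deletes $s$ and appends to the listing a copy $x'$ of each $x\in S$, in the same order. For $x\neq e$,
\begin{itemize}
\item
the parent of $x'$ is the copy of the parent of $x$,
\item
$tg(x')=tg(x)'$ if $tg(x)\in S$, and $tg(x')=tg(x)$ otherwise,
\item
$x'$ is marked iff $x$ is marked.
\end{itemize}
The node $e'$ is described by the following table, and it becomes the last child of its parent.
\begin{center}
{\rm
\begin{tabular}{c|lll}
$w$ & parent & target & mark \\ \hline
0 & the parent of $e$ & $tg(e)$ & as for $e$ \\
1 & the parent of $s$ & $tg(e)$ & as for $e$ \\
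2 & the parent of $s$ & $e$ & unmarked
\end{tabular}}
\end{center}
\end{dfn}

Every ancestor of $e$ is an ancestor of $e'$, and so is $e$ itself when $w>0$. Hence targets are still ancestors, and the result is a double tree.

\begin{dfn}
Write $\bfD\vdash\bfE$ if $\bfE$ can be reached from $\bfD$ by finitely many moves and trimmings.
\end{dfn}

\begin{lem}
\label{ldup}
Assume the last $i\geq 1$ nodes of $\bfD$ are inert leaves that are children of a node $y$ other than the root. Form $\bfE$ as follows. Delete these leaves. Add a copy of what remains of the subtree at $y$, with $y'$ as the next sibling of $y$, copying the marks and the targets inside the subtree and retaining the targets outside it. Then give $i-1$ inert leaves to $y'$ as its last children. Then $\bfD\vdash\bfE$.
\end{lem}
{\bf Proof.}
Make the move of width 0 and delete the $i-1$ old leaves that remain.
\qed

\section{Reducing Hydras to Double Trees}
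\label{sre}

In this section we show that moves and trimmings can follow any battle. A node of a hydra will be replaced by a path with one node for each of several consecutive levels. These paths correspond to the chains of new roots in [\ref{rca}].

\begin{dfn}
\label{dcode}
Assume $\sfH$ is a hydra and $c<\omega$. A {\bf code of $\sfH$ with $c$ ticks} is a double tree of the following form.

The root $r$ has a single child $o$. The children of $o$ are $c$ leaves, called {\bf ticks}, followed by a node $h$. The subtree at $h$ is obtained from $\sfH$ by identifying its root with $h$ and replacing every other node $x$ by a path. The paths of the children of $x$ are attached, in order, to the end of the path of $x$.
\begin{itemize}
\item
If $x$ has label $\omega$, its path is $x^\circ,x^\omega$.
\item
If $x$ has label $v<\omega$, its path is $x^\circ,x^v,x^{v+1},\ldots,x^m$ for some finite $m\geq v$ that may depend on $x$. We call $x^m$ the {\bf top} of $x$.
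\item
As an exception, the path of a leaf with label $0$ may consist of $x^\circ$ alone.
\end{itemize}
The node $x^k$ has {\bf level} $k$, and the other nodes have no level. The marked nodes are those of level $\omega$. The targets satisfy the following conditions.
\begin{itemize}
\item[{\rm (C1)}]
Each $x^\circ$ has target $o$. The ticks, $o$, $h$ and the nodes of level $0$ have target $r$.
\item[{\rm (C2)}]
If $0<k\leq\omega$, the target of a node of level $k$ is its nearest ancestor of level less than $k$.
\item[{\rm (C3)}]
If $0<k<\omega$, that target has level $k-1$ and is not a top.
\end{itemize}
\end{dfn}

By (C2), the target of $x^\omega$ is the top of the nearest ancestor of $x$ with a finite label. By (C3), only marked nodes have tops as targets.

\begin{lem}
\label{lcode}
Every hydra has a code with $c$ ticks. If the hydra has $k$ nodes besides the root and its only finite label is $0$, it has such a code with $2k+c+3$ nodes.
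\end{lem}
{\bf Proof.}
Give every top the same level $m$, the largest finite label, and define the targets by (C1) and (C2). If $x$ has finite label $v>0$, the target of $x^v$ is $y^{v-1}$, where $y$ is the nearest ancestor of $x$ with label less than $v$. If $v<k\leq m$, the target of $x^k$ is $x^{k-1}$. Neither target has level $m$, so (C3) holds. When $m=0$, every path has two nodes.
\qed

\begin{lem}
\label{lsteps}
Assume $\sfH$ is a hydra that is not dead, $\sigma$ is its last node, and $\bfD$ is a code of $\sfH$ with $c$ ticks.
\begin{enumerate}
\item
If $\sigma$ has label $0$ and $n+3\leq c$, then $\bfD\vdash\bfE$ for a code $\bfE$ of $\sfH(n)$ with $c+3$ ticks.
\item
If $\sigma$ has label $u+1$, then $\bfD\vdash\bfE$ for a code $\bfE$ of $\sfH(n)$ with $c$ ticks.
\end{enumerate}
Now assume $\sigma$ has label $\omega$, $\varepsilon$ is its nearest ancestor with a finite label, and the top of $\varepsilon$ in $\bfD$ has level $m$.
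\begin{enumerate}
\item[3.]
$\bfD\vdash\bfE$ for a code $\bfE$ of $\sfH$ with $\sigma$ deleted, in which there are $c$ ticks and the top of $\varepsilon$ has level $m+1$.
\item[4.]
If $n<m$, then $\bfD\vdash\bfE$ for a code $\bfE$ of $\sfH(n)$ with $c$ ticks.
\end{enumerate}
\end{lem}
{\bf Proof.}
Unless stated otherwise, a copy is given the level of its original.

\medskip

{\bf Part 1.}
Trim the path of $\sigma$ to $\sigma^\circ$. This node is now last and has target $o$. The move of width 1 replaces it by a copy of the rest of the subtree at $o$. Delete all the new nodes except the copies of the ticks. We now have a code of $\sfH$ with $\sigma$ deleted, followed in the listing by $c$ inert leaves. These are children of the former parent of $\sigma^\circ$.

Suppose the parent $\tau$ of $\sigma$ is not the root of $\sfH$. Make the $c$ leaves children of $\tau^\circ$ and apply Lemma \ref{ldup} $n$ times. Each copy of the subtree at $\tau^\circ$ has the same ancestors as the original, so (C1)--(C3) continue to hold. Whether or not $\tau$ is the root, we thus reach a code of $\sfH(n)$ with $c$ ticks, followed by at least three inert leaves that are descendants of $h$.

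Make these leaves children of $h$. Apply Lemma \ref{ldup} to $h$ and delete all descendants of the old node $h$. That node becomes a new tick, and its copy takes over the role of $h$. Do this three times, and then delete any of the extra leaves that are left.

\medskip

{\bf Part 2.}
Let $\varepsilon$ be as in (H2). Trim the path of $\sigma$ so that it ends with $s=\sigma^{u+1}$. By (C2) and (C3), the target of $s$ is $e=\varepsilon^u$. Make the move of width 1.

If $\varepsilon^m$ is the top of $\varepsilon$, then $\sigma^\circ$ followed by the copies of $\varepsilon^u,\ldots,\varepsilon^m$ serves as the path of the new node with label $u$. The copy of $\sigma^\circ$ serves as the path of the new leaf with label $0$. So the tree has the shape of a code of $\sfH(n)$, and (C1) holds.

It remains to check (C2) and (C3) for the copy $y'$ of a node $y$ of level $k>0$. If $tg(y)$ lies in the subtree at $e$, then $tg(y')=tg(y)'$ and both conditions are inherited from $y$.

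Otherwise no ancestor of $y$ in that subtree has level less than $k$. Since $e$ is $y$ or an ancestor of $y$, this gives $k\leq u$. The ancestors of $y'$ fall into three groups:
\begin{itemize}
\item
the copies of the ancestors of $y$ in the subtree at $e$,
\item
$e$ and the nodes between $e$ and $s$,
\item
the ancestors of $e$.
\end{itemize}
No node in the first group has level less than $k$. The same is true of the second group, whose levels are at least $u$ by (C2) for $s$. Hence the nearest ancestor of $y'$ of level less than $k$ is $tg(y)$, which equals $tg(y')$. Condition (C3) is again inherited from $y$.

\medskip

{\bf Part 3.}
The last node $\sigma^\omega$ is marked and has target $e=\varepsilon^m$. Make the move of width 2. Then delete all the old descendants of $e$, together with the copy of $\sigma^\circ$. None of these is the target of a remaining node. Now $e'$ is the only child of $e$. Give it level $m+1$ and regard it as the new top of $\varepsilon$. The tree has the required shape, and (C1) holds.

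The target of $e'$ is $e$, which has level $m$ and is no longer a top. So (C2) and (C3) hold for $e'$. Let $y'$ be any other copy, of level $k>0$.
\begin{itemize}
\item
If $tg(y)$ is a descendant of $e$, both conditions are inherited from $y$.
\item
If $tg(y)=e$, then $k=\omega$ by (C3). The target of $y'$ is $e'$, as (C2) requires.
\item
If $tg(y)$ is an ancestor of $e$, then $k\leq m$. So neither $e$ nor $e'$ has level less than $k$, and $tg(y')=tg(y)$ is as required.
\end{itemize}

\medskip

{\bf Part 4.}
Taking targets repeatedly from $\sigma^\omega$ leads through nodes of levels $m,m-1,\ldots,n$. Let $z$ be the one of level $n$. It is the target of a node of level $n+1$, so it is not a top. By (C2), no node between $z$ and $\sigma^\omega$ has level at most $n$. Unmark $\sigma^\omega$, give it target $z$, and regard it as $\sigma^{n+1}$.
\qed

\bigskip

For a hydra $\sfH$, let $\sfH^\sharp$ be obtained by giving every node with label $\omega$ a new leftmost child, a leaf with label $0$.

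\begin{thm}
\label{tsim}
Assume $\bfD$ is a code of $\sfH^\sharp$ with six ticks. If the term $\sfH_t$ of the battle with $\sfH$ is defined, then $\bfD\vdash\bfE$ for a code $\bfE$ of $(\sfH_t)^\sharp$ with at least $t+5$ ticks.
\end{thm}
{\bf Proof.}
We use induction on $t$, adding the claim that $\bfE$ has at least $t+6$ ticks unless $\sfH_t$ was produced by (H2). This is clear for $t=0$.

Assume it holds for $t$, with $c$ ticks, and that $\sfH_t$ is not dead. Let $n=t+1$, so that $c\geq n+4$. Let $\sigma$ be the last node of $\sfH_t$. If $\sigma$ has a finite label, it is also the last node of $(\sfH_t)^\sharp$, and $(\sfH_t)^\sharp(n)=(\sfH_{t+1})^\sharp$.

\medskip

{\bf Case 1.} $\sigma$ has label $0$.

Part 1 of Lemma \ref{lsteps} gives a code of $(\sfH_{t+1})^\sharp$ with $c+3\geq t+8$ ticks.

\medskip

{\bf Case 2.} $\sigma$ has label $u+1$.

A hydra produced by (H2) has a last node with label $0$. So $\sfH_t$ was not produced by (H2), and $c\geq t+6$. Part 2 of Lemma \ref{lsteps} gives a code of $(\sfH_{t+1})^\sharp$ with $c$ ticks.

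\medskip

{\bf Case 3.} $\sigma$ has label $\omega$.

The last node of $(\sfH_t)^\sharp$ is the extra child of $\sigma$. Apply part 1 of Lemma \ref{lsteps} with $n+1$ in place of $n$. In the hydra now coded, the subtree at $\sigma$ has been replaced by $n+2$ sibling leaves with label $\omega$. They have the same nearest ancestor $\varepsilon$ with a finite label. Apply part 3 $n+1$ times. One of these leaves remains, and the top of $\varepsilon$ has level greater than $n$. Part 4 changes the label of that leaf to $n+1$. The result is a code of $(\sfH_{t+1})^\sharp$ with $c+3\geq t+8$ ticks.
\qed

\section{From Periods to Termination}
\label{sper}

The goal of this section is the following bound.

\begin{thm}
\label{tbound}
$(\PA+\LP)$ If $\bfD$ is a double tree with $N$ nodes and $\bfD\vdash\bfE$, then $\bfE$ has at most $F(2^{4N})$ nodes.
\end{thm}

We need three standard facts, all provable in Peano arithmetic $\PA$ (see [\ref{rla}], [\ref{rdj}] or Chapter X of [\ref{rde}]).
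\begin{itemize}
\item[(L1)]
Reduction modulo $2^n$ is a homomorphism from $A_{n+1}$ to $A_n$.
\item[(L2)]
$\pi_n(p)$ divides $2^n$, and equals $2^n$ iff $p=0$. Moreover, $p*q=0$ iff $\pi_n(p)$ divides $q$.
\item[(L3)]
If $p\in A_{n+1}$ reduces to $\bar p\in A_n$, then $\pi_{n+1}(p)$ is $\pi_n(\bar p)$ or $2\pi_n(\bar p)$.
\end{itemize}

Assume $\LP$ for the rest of the section. For a strictly increasing $f:\omega\to\omega$ other than the identity, let $\crit f$ be the least number moved by $f$. Such an $f$ moves every number from $\crit f$ on, and $\crit(f\circ g)=\min\{\crit f,\crit g\}$.

The next lemma is essentially in [\ref{rdj}]. We include a proof in order to show that $\LP$ is all it needs.

\begin{lem}
\label{lalg}
There is a family ${\cal E}$ of strictly increasing functions on $\omega$, none of them the identity, such that
\begin{enumerate}
\item
$J\in{\cal E}$, $\crit J=0$, and ${\cal E}$ is closed under composition;
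\item
for all $f,g\in{\cal E}$ there is $f[g]\in{\cal E}$ with
$$f[g]\circ f=f\circ g \qquad\mbox{and}\qquad \crit f[g]=f(\crit g)$$
\end{enumerate}
\end{lem}
{\bf Proof.}
Consider the terms built from one generator ${\sf j}$ by a binary product. Let $[a]_n$ be the value of the term $a$ in $A_n$ when ${\sf j}$ has value $1$. Define, whenever these maxima exist,
$$c(a)=\max\{n : [a]_n=0\} \qquad\qquad \hat a(k)=\max\{n : \pi_n([a]_n)\leq 2^k\}$$
By (L1)--(L3), both sets are initial segments of $\omega$. The first contains $0$ and the second contains $k$. Call $a$ {\it regular} if $c(a)$ exists and $\hat a$ is total. The product $d_k=(\cdots(({\sf jj}){\sf j})\cdots){\sf j}$ with $2^k$ factors has value $2^k$ in every table, so $c(d_k)=k$.

\medskip

{\bf Claim 1.} Assume $c(b)=k$. Then $c(ab)$ exists iff $\hat a(k)$ exists, and in that case they are equal.

It suffices to show that $[ab]_n=0$ iff $\pi_n([a]_n)\leq 2^k$. For $n\leq k$ both statements hold. For $n>k$, the largest power of 2 dividing $[b]_n$ is $2^k$, and (L2) applies.

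\medskip

{\bf Claim 2.} Every term is regular, $c(ab)=\hat a(c(b))$, and $\widehat{ab}\circ\hat a=\hat a\circ\hat b$.

We have $c({\sf j})=0$ and $\hat{\sf j}=J$, so ${\sf j}$ is regular by $\LP$. Assume $a$ and $b$ are regular. Claim 1 gives
$$c(ab)=\hat a(c(b)),\qquad c(ad_k)=\hat a(k),\qquad c(a(bd_k))=\hat a(\hat b(k))$$
The terms $a(bd_k)$ and $(ab)(ad_k)$ have the same value in every table. By Claim 1 again, $\widehat{ab}(\hat a(k))$ exists and equals $\hat a(\hat b(k))$. Since $\hat a(k)\geq k$, it follows that $\widehat{ab}(k)$ exists. So $ab$ is regular, and the claim follows by induction on terms.

\medskip

By (L3), the period of $[a]_n$ at $n=\hat a(k)+1$ is exactly $2^{k+1}$. Hence $\hat a$ is strictly increasing. Also $\hat a(k)=k$ iff $\pi_{k+1}([a]_{k+1})=2^{k+1}$, which by (L2) holds iff $k<c(a)$. So $\crit\hat a=c(a)$.

Let ${\cal E}$ consist of the nonempty finite compositions of functions $\hat a$. For $g=\hat b_1\circ\cdots\circ\hat b_l$, take
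$$\hat a[g]=\widehat{ab_1}\circ\cdots\circ\widehat{ab_l}$$
This is as required by Claim 2. For longer compositions, take $(f_1\circ f_2)[g]=f_1[f_2[g]]$.
\qed

\bigskip

Members of ${\cal E}$ are given by finite sequences of terms. So quantifiers over ${\cal E}$ are number quantifiers, and every induction in this section is available in $\PA$.

\begin{dfn}
A {\bf block} is a tuple $B=(B_0,B_1,B_2,B_3)$ of natural numbers in strictly increasing order. Write $B<C$ if $B_3<C_0$. For $B<C$ and $w\leq 2$, write $B\to_wC$ if some $f\in{\cal E}$ satisfies
$$\crit f=B_0,\qquad f(B_i)=C_i\mbox{ for }i<w,\qquad C_w\leq f(B_w),\qquad f(C_w)\leq C_{w+1}$$
We call this a {\bf link of width $w$}, and $f$ a {\bf witness} for it.
\end{dfn}

Functions are applied to blocks entry by entry.

\begin{lem}
\label{llink}
Assume $B\to_wC$.
\begin{enumerate}
\item
If $g\in{\cal E}$ then $g(B)\to_wg(C)$.
\item
If $B<D$, $D_i=C_i$ for $i<w$, $D_w\leq C_w$ and $C_{w+1}\leq D_{w+1}$, then $B\to_wD$.
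\item
If $C\to_wD$ then $B\to_wD$.
\end{enumerate}
\end{lem}
{\bf Proof.}
Let $f$ witness $B\to_wC$. Then $g[f]$ is a witness for part 1, and $f$ itself is a witness for part 2.

For part 3, let $g$ witness $C\to_wD$. Since $\crit g=C_0$, we have $g(B)=B$. So $B\to_wg(C)$ by part 1. Now $g(C_i)=D_i$ for $i<w$ and $D_w\leq g(C_w)$. Since $C_{w+1}<D_w$, also $g(C_{w+1})<g(D_w)\leq D_{w+1}$. Apply part 2 with $g(C)$ in place of $C$.
\qed

\begin{dfn}
A {\bf realization} of a double tree {\bf below $K$} assigns a block $B(x)$ with entries less than $K$ to every node $x$, so that the blocks increase along the listing and, for every $x$ other than the root,
\begin{itemize}
\item
$B(y)\to_0B(x)$, where $y$ is the parent of $x$,
\item
$B(tg(x))\to_1B(x)$,
\item
$B(tg(x))\to_2B(x)$ if $x$ is marked.
\end{itemize}
\end{dfn}

\begin{lem}
\label{lstart}
A double tree with $N$ nodes has a realization below $F(2^{4N})$.
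\end{lem}
{\bf Proof.}
The function $F$ is strictly increasing because $\crit J=0$. Define $J_0=J$ and $J_{a+1}=J[J_a]$. Induction on $a$ shows that $\crit J_a=F(a)$ and that $J_a(F(i))=F(i+1)$ for $i\geq a$.

For $l<N$, give the node in position $l$ of the listing the block
$$\bigl(F(2^{4l}),F(2^{4l+1}),F(2^{4l+2}),F(2^{4l+3})\bigr)$$
We show that $B\to_wC$ for any two of these blocks with $B<C$ and any $w\leq 2$. Write $B_i=F(a_i)$ and $C_i=F(b_i)$, and let $\delta_i=b_i-a_i$. Then $\delta_0>0$ and $\delta_{i+1}=2\delta_i$. With exponents denoting iteration, let
$$f=J_{a_0}^{\delta_0}\circ J_{a_1}^{\delta_1-\delta_0}\circ\cdots\circ J_{a_w}^{\delta_w-\delta_{w-1}}$$
Then $\crit f=B_0$. For $i\leq w$, the factors with subscripts $a_{i+1},\ldots,a_w$ fix $F(a_i)$, and the others raise its index by a total of $\delta_i$. So $f(B_i)=C_i$. Finally,
$$f(C_w)=F(b_w+\delta_w)\leq F(2b_w)=C_{w+1}$$
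\qed

\begin{lem}
\label{lkeep}
If $\bfD$ has a realization below $K$ and $\bfD\vdash\bfE$, then $\bfE$ has a realization below $K$.
\end{lem}
{\bf Proof.}
It suffices to treat a single trimming or move. Let $B$ realize $\bfD$ below $K$.

By part 3 of Lemma \ref{llink}, $x<_1y$ implies $B(x)\to_0B(y)$, and $x<_2y$ implies $B(x)\to_1B(y)$. So if $\varphi$ is a covering of $\bfE$ into $\bfD$, then $B\circ\varphi$ realizes $\bfE$.

Now consider a move of width $w$, with $s$, $e$ and $S$ as in Definition \ref{dmove}. Let $f$ witness $B(e)\to_wB(s)$. Keep the blocks of the old nodes, and define
$$B(x')=f(B(x))\qquad\mbox{for }x\in S$$
If $x\in S$ and $i$ is an entry of $B(x)$, then $B(e)_0\leq i<B(s)_0$. Therefore
$$B(s)_0\leq f(B(e)_0)\leq f(i)<f(B(s)_w)\leq B(s)_{w+1}$$
So the new blocks lie below $K$ and follow the blocks of the remaining old nodes. They are in the right order among themselves because $f$ is strictly increasing.

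Since $\crit f=B(e)_0$, the function $f$ fixes the block of every ancestor of $e$. Hence part 1 of Lemma \ref{llink} turns the links into $B(x)$ into the links required for $x'$, for every $x\in S$ other than $e$. It also provides the links of width at least $w$ that are required for $e'$.

Assume $v<w$. The blocks $B(e')$ and $B(s)$ agree in the entries $0,\ldots,v$, and $B(s)_{v+1}\leq B(e')_{v+1}$. By part 2 of Lemma \ref{llink}, every link of width $v$ into $B(s)$ is also a link into $B(e')$. This provides the link from the parent of $s$ when $w\geq 1$, and the link from $tg(s)=e$ when $w=2$. No other links are required.
\qed

\bigskip

\noindent{\bf Proof of Theorem \ref{tbound}.}
By Lemmas \ref{lstart} and \ref{lkeep}, $\bfE$ has a realization below $F(2^{4N})$. Distinct nodes have blocks with distinct first entries.
\qed

\begin{thm}
\label{tmain}
$(\PA+\LP)$ The battle with every hydra ends, and
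$$\ell(\sfH^n)\leq F(2^{16n+44})$$
for all $n$.
\end{thm}
{\bf Proof.}
Given a hydra $\sfH$, let $\bfD$ be a code of $\sfH^\sharp$ with six ticks, and let $N$ be its number of nodes. If $\sfH_t$ is defined, Theorem \ref{tsim} gives $\bfD\vdash\bfE$ for some $\bfE$ with more than $t$ nodes. The proof of that theorem is finitary, so it is available in $\PA$. By Theorem \ref{tbound}, $t<F(2^{4N})$. So the battle ends within that many steps.

The hydra $(\sfH^n)^\sharp$ has $2n+1$ nodes besides the root, and its only finite label is $0$. By Lemma \ref{lcode}, we may take $N=4n+11$.
\qed

\section{Applications: Growth and Independence}

\noindent{\bf Proof of the Independence Theorem.}
The theory $\CABI$ contains $\PA$. If it proved $\LP$, then by Theorem \ref{tmain} it would prove that the battle with $\sfH^n$ ends for all $n$. This contradicts part 1 of Theorem \ref{tbu}.
\qed

\bigskip

\noindent{\bf Proof of the Growth Theorem.}
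Let $g$ be provably total in $\CABI$. We may assume $g$ is nondecreasing. The function $n\mapsto g(2^{16n+60})$ is also provably total, so it is eventually less than $\ell(\sfH^n)$ by part 2 of Theorem \ref{tbu}. For large $m$, choose $n$ with $2^{16n+44}\leq m<2^{16n+60}$. By Theorem \ref{tmain},
$$g(m)\leq g(2^{16n+60})<\ell(\sfH^n)\leq F(2^{16n+44})\leq F(m)$$
\qed

\bigskip

The Growth Theorem has a consequence for the periods themselves.

\begin{cor}
Assume $\LP$. If $g$ is provably total in $\CABI$, there are infinitely many $k$ such that $\pi_{g(k)}(1)\leq 2^k$.
\end{cor}
{\bf Proof.}
Otherwise $J(k)<g(k)$ for all but finitely many $k$. Then $J$ is bounded everywhere by a nondecreasing provably total function $g_1$. So $F(m)\leq g_1^m(0)$ for all $m$. The right side is provably total, contradicting the Growth Theorem.
\qed

\bigskip

Laver [\ref{rla}] also deduced from his embedding that $1$ generates a free left distributive algebra in the inverse limit of the tables. This statement is subject to the same lower bound.

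\begin{cor}
$\CABI$ does not prove that any two terms in one generator with the same value in every $A_n$ are equal modulo the left distributive law.
\end{cor}
{\bf Proof.}
The statement implies $\LP$ in $\PA$, as in [\ref{rdj}]. Indeed, suppose $\pi_n(1)\leq 2^k$ for all $n$. In the notation of Lemma \ref{lalg}, ${\sf j}d_k$ has value $0$ in every table. So $({\sf j}d_k){\sf j}$ and ${\sf j}$ always have the same value. But the left distributive law only transforms products into products.
\qed

\begin{cor}
$\LP$ does not follow from the graph minor theorem over $\CAo$.
\end{cor}
{\bf Proof.}
Krombholz and Rathjen [\ref{rkr}] show that the graph minor theorem is provable in $\CAo$ with $\Pi^1_2$ bar induction and $\Pi^1_3$ induction. That theory is contained in $\CABI$.
\qed

\bigskip

Only links of width at most 2 were needed to follow the hydra. With longer blocks, the proofs of Lemmas \ref{llink} and \ref{lstart} work for links of any finite width. It is natural to ask whether the wider links can be used to show that $\LP$ is unprovable in second order arithmetic, or in ${\bf ZFC}$.

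\begin{center}
REFERENCES
\end{center}

\begin{enumerate}
\item
\label{rbu}
W. Buchholz, {\it An independence result for $(\Pi^1_1$-CA$)+$BI,} Annals of Pure and Applied Logic 33 (1987), pp. 131-155.
\item
\label{rca}
T. Carlson, {\it Analysis of a double Kruskal theorem,} arXiv preprint, March 2016.
\item
\label{rde}
P. Dehornoy, {\bf Braids and Self-Distributivity,} Progress in Mathematics 192, Birkh\"auser, Basel, 2000.
\item
\label{rdo}
R. Dougherty, {\it Critical points in an algebra of elementary embeddings,} Annals of Pure and Applied Logic 65 (1993), pp. 211-241.
\item
\label{rdj}
R. Dougherty and T. Jech, {\it Finite left-distributive algebras and embedding algebras,} Advances in Mathematics 130 (1997), pp. 201-241.
\item
\label{rhu}
R. Hunter, {\it Well-orderedness of the Bashicu matrix system,} arXiv preprint, 2023.
\item
\label{rkr}
M. Krombholz and M. Rathjen, {\it Upper bounds on the graph minor theorem,} {\bf Well-Quasi Orders in Computation, Logic, Language and Reasoning,} (P. Schuster, M. Seisenberger and A. Weiermann, editors), Trends in Logic 53, Springer, 2020, pp. 145-159.
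\item
\label{rla}
R. Laver, {\it On the algebra of elementary embeddings of a rank into itself,} Advances in Mathematics 110 (1995), pp. 334-346.
\item
\label{rqi}
R. Qi, {\it Notes on Laver tables,} arXiv preprint, 2025.
\item
\label{rsi}
S. G. Simpson, {\bf Subsystems of Second Order Arithmetic,} second edition, Cambridge University Press, 2009.
\end{enumerate}

\end{document}
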